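# A $p$-adic Riemann–Hilbert theorem for regular connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every algebraic flat connection with regular singularities on a smooth quasi-projective variety over $\overline{\mathbb Q}_p$ is associated with a continuous $B_{\rm dR}$-representation of the étale fundamental group. The representation converges on a disc around the point at infinity of the Fargues–Fontaine curve, and the resulting tensor functor is fully faithful after extension of scalars. No smallness, properness, liftability or good reduction is assumed. As an application, every rigid connection comes from a de Rham $p$-adic local system, for every prime $p$.

## 1. Introduction

This paper constructs the $p$-adic monodromy representation of an arbitrary regular connection. We turn the connection into a logarithmic crystal and apply Frobenius to it repeatedly, correcting the lattice at each step so that its reduction stays semistable. The resulting sequence approaches a periodic object in characteristic $p$, from which we obtain the representation.

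### 1.1. Background

Over $\mathbb C$, Deligne [De] identified regular connections on a smooth variety with representations of its fundamental group. Over a $p$-adic field, Scholze [Sc], Liu–Zhu [LZ] and Diao–Lan–Liu–Zhu [DLLZb] attach a regular connection $D_{\rm dR}(L)$ to each de Rham local system $L$. The connections obtained in this way are special; for example, their exponents are rational.

In the other direction, a connection $V$ has a sheaf of solutions
$$\mathbb M(V)=(V\otimes\mathcal O\mathbb B_{\rm dR})^{\nabla=0}.$$
Chen–Liu–Wang–Yu–Zhu [CLWYZ] refined this construction to an equivalence over Robba rings, for small objects on a liftable semistable formal scheme. In both cases the solutions form a module over a period *sheaf*, and such modules are much more general than representations. We ask whether $\mathbb M(V)$ always comes from a representation of the étale fundamental group, as it would over $\mathbb C$. We show that it does.

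### 1.2. Main results

Put $C=\mathbb C_p$, let $\xi$ generate the kernel of $\theta:A_{\inf}\to\mathcal O_C$, and put
$$B_s=A_{\inf}[\xi/p^s]^\wedge_p[1/p]\subset B_{\rm dR}^+\qquad(s\ge2).$$
This is the ring of functions on a closed disc around $\xi=0$. It receives the Robba rings $\widetilde{\mathbf C}^I$ of [CLWYZ] with $1\in I$. A $B_{\rm dR}$-representation is called *continuous* if it has a stable $B_{\rm dR}^+$-lattice on which the action is continuous.

Fix a Galois-invariant $\mathbb Q$-linear retraction $\tau:\overline{\mathbb Q}_p\to\mathbb Q$. For example, compose the normalized trace with any retraction $\mathbb Q_p\to\mathbb Q$. This choice only serves to normalize exponents at infinity. It plays no role when they are rational.

**Theorem 1.1.** *Let $U$ be a smooth connected quasi-projective variety over $\overline{\mathbb Q}_p$. There is an exact tensor functor $V\mapsto\mathbb L(V)$ from regular flat connections on $U$ to continuous $B_{\rm dR}$-representations of $\pi_1(U)$, with natural isomorphisms*
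$$\mathbb L(V)\otimes\mathbb B_{\rm dR}\cong\mathbb M(V).$$
*It is uniquely determined by a condition at infinity (Definition 5.1), and it has the following properties.*

1. *It commutes with pull-back and with Galois conjugation. For $x\in U(\overline{\mathbb Q}_p)$ we have $\mathbb L(V)_x=V_x\otimes B_{\rm dR}$.*
2. *In a suitable basis, $\mathbb L(V)$ is a continuous homomorphism $\pi_1(U)\to{\rm GL}_r(B_s)$ for some $s$.*
3. *For $i=0,1$ we have $H^i_{\rm dR}(U,V)\otimes B_{\rm dR}\cong H^i(\pi_1(U),\mathbb L(V))$. In particular,*
$${\rm Hom}(V,V')\otimes B_{\rm dR}={\rm Hom}(\mathbb L(V),\mathbb L(V')).$$
4. *If $L$ is a de Rham $\mathbb Z_p$-local system on a model of $U$ over a finite extension of $\mathbb Q_p$, then $\mathbb L(D_{\rm dR}(L))=L\otimes B_{\rm dR}$.*

Here $H^1$ classifies continuous extensions. We do not give an intrinsic description of the essential image. The main step is the following statement on a compactification.

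**Theorem 1.2.** *Let $K/\mathbb Q_p$ be finite. Let $(X,D)$ be the generic fibre of a projective strictly semistable pair over $\mathcal O_K$, with $X$ geometrically connected and polarized by an ample bundle on the model. Let $\overline V$ be a logarithmic flat connection of rank $r$ on $(X,D)$ with vanishing rational Chern classes. Let ${\rm Fil}$ be a Griffiths transverse filtration whose graded Higgs sheaf is torsion-free and geometrically slope semistable.*

*Then ${\rm Fil}$ is a filtration by subbundles, and the $\mathbb B_{\rm dR}^+$-local system*
$$\mathbb M^+={\rm Fil}^0(\overline V\otimes\mathcal O\mathbb B_{\rm dR,log})^{\nabla=0}$$
*on the pro-Kummer étale site of $X_C$ comes from a continuous representation $\pi_1((X-D)_{\overline K})\to{\rm GL}_r(B_s)$ for some $s$.*

The finiteness of the residue field of $K$ is essential to the proof.

### 1.3. Application

Simpson conjectured that rigid connections are of geometric origin [Si92]. If so, they come from de Rham local systems at every prime. We prove this consequence, without assuming cohomological rigidity.

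**Theorem 1.3.** *Let $U$ be as in Theorem 1.1. Let $V$ be an irreducible rigid regular connection on $U$, with determinant of finite order and quasi-unipotent monodromy at infinity. Then there is a de Rham $\mathbb Z_p$-local system $L$ on a model $U_K$, with $K/\mathbb Q_p$ finite, such that $V$ is a direct summand of $D_{\rm dR}(L)\otimes_K\overline{\mathbb Q}_p$.*

### 1.4. Comparison with previous works

- The equivalence of [CLWYZ] holds on a whole annulus and over perfectoid bases, but requires smallness. We remove smallness and obtain representations, at the price of working over $\overline{\mathbb Q}_p$ and on a disc that depends on $V$. A $B_{\rm dR}^+$-deformation of the $p$-adic Simpson equivalence, due to Bhatt–Heuer–Petrov–Vologodsky, is announced in [Bh].

- Non-abelian comparison theorems are known for unipotent connections [AIK] and for extensions of a given crystalline local system [Ol]. Theorem 1.1 needs no local system as input.

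- Modulo $\xi$, Theorem 1.2 bears on Faltings' question of which Higgs bundles come from representations [Fa]. Deninger–Werner [DW] treated bundles with strongly semistable reduction. Xu–Zhu [XZ] recently treated rank two bundles with non-zero nilpotent Higgs field on curves, for a suitably chosen lifting of the curve.

- Our iteration is modelled on the Higgs–de Rham flow of Lan–Sheng–Zuo [LSZ] and Langer [La14]. The use of Frobenius periodicity goes back to Lange–Stuhler [LS]. We run the flow on a variant of the crystals of [BS, MT], using Langton's modifications. This removes the restrictions on the rank and on the ramification. The final passage from triviality modulo a small power of $p$ to a representation follows an idea from [DW, Wü].

### 1.5. Organization of the paper

In §2 we describe $\mathbb M(V)$ over the convergent period rings. In §3 we set up logarithmic crystals and their stability. In §4 we study Frobenius and prove Theorem 1.2. Theorem 1.1 is proved in §5 and Theorem 1.3 in §6.

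## 2. Period sheaves and logarithmic connections

A *good pair* $(X,D)$ is a connected smooth projective variety over $\overline{\mathbb Q}_p$ with a simple normal crossings divisor. We use the pro-Kummer étale site of $X_C$ and its basis of log affinoid perfectoid objects [DLLZa, §5]. The universal Kummer étale cover $\widetilde X$ has Galois group $\pi_1(X-D)$. All connections are integrable.

### 2.1. Convergent period rings

For an affinoid perfectoid $(S,S^+)$ over $C$, put
$$\mathbb A_s(S)=\mathbb A_{\inf}(S)[\xi/p^s]^\wedge_p,\qquad \mathbb B^\dagger(S)=\varinjlim_s\mathbb A_s(S)[1/p].$$

**Lemma 2.1.** *Let $s\ge2$.*

1. *The ring $\mathbb A_s(S)$ is $p$-torsion-free, $p$ and $[p^\flat]$ generate the same ideal in it, and $\mathbb A_s(S)/p=(S^+/p)[\xi/p^s]$ is a polynomial ring. The map $\mathbb A_s(S)[1/p]\to\mathbb B^+_{\rm dR}(S)$ is injective, and is bijective modulo each power of $\xi$.*
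2. *Given $m$, each element of $\xi\mathbb B^\dagger(S)$ lies in $p^m\mathbb A_s(S)$ for $s\gg0$. Hence $(\mathbb B^\dagger(S),\xi)$ is a henselian pair, and $\overline{\mathbb Q}_p\subset\mathbb B^\dagger(S)$.*

*Proof.* For item (1): The ring is the $p$-adic completion of $\mathbb A_{\inf}(S)[y]/(p^sy-\xi)$, in which $(p,y)$ is a regular sequence. Taking $\xi=p-[p^\flat]$ gives $[p^\flat]=p(1-p^{s-1}y)$. The ideal $\bigcap_k y^k\mathbb A_s(S)$ vanishes modulo $p$, and the quotients by $y^k$ are $p$-torsion-free. So this ideal is $p$-divisible, hence zero. The assertions follow.

For item (2): Use $\xi/p^s=p^{s'-s}\cdot\xi/p^{s'}$. ∎

**Lemma 2.2.** *Let $a\in\mathcal O_C$ divide $p$. Then $H^1(\widetilde X,\mathcal O^+/a)$ is almost zero. Moreover $H^0(\widetilde X,\mathbb B_{\rm dR}^+)=B_{\rm dR}^+$.*

*Proof.* Let $K_a$ be the cone of $R\Gamma(\widetilde X,\mathbb F_p)\otimes\mathcal O_C/a\to R\Gamma(\widetilde X,\mathcal O^+/a)$. The primitive comparison theorem [DLLZa, Thm. 6.2.1], applied to the finite covers of $X$, says that $K_p$ is almost zero. The sequences
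$$0\to\mathcal O^+/a\to\mathcal O^+/p\to\mathcal O^+/(p/a)\to0$$
then give almost isomorphisms $K_a\cong K_{p/a}[-1]\cong K_a[-2]$. As $K_a$ is bounded below, it is almost zero. Now use $H^0(\widetilde X,\mathbb F_p)=\mathbb F_p$, $H^1(\widetilde X,\mathbb F_p)=0$, and dévissage. ∎

### 2.2. The sheaf of solutions

Let $\overline V$ be a logarithmic connection on a good pair, and put $\mathbb M(\overline V)=(\overline V\otimes\mathcal O\mathbb B_{\rm dR,log})^{\nabla=0}$.

A *frame* on a log affinoid perfectoid $S$ consists of an affine open ${\rm Spec}\,R\subset X$ receiving $S$, étale coordinates $T_1,\dots,T_d$ on it with $D=\{T_1\cdots T_d=0\}$, and compatible $p$-power roots of the $T_i$ on $S$. By Lemma 2.1, a frame defines a $\overline{\mathbb Q}_p$-algebra map $\sigma:R\to\mathbb B^\dagger(S)$ with $\sigma(T_i)=[T_i^\flat]$. The local description of $\mathcal O\mathbb B_{\rm dR,log}$ in [DLLZb, §2.3] gives
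$$\mathbb M(\overline V)(S)=\overline V\otimes_\sigma\mathbb B_{\rm dR}(S).$$
For a second frame $\sigma'$, the transition map is the Taylor series
$$v\otimes_{\sigma'}1\longmapsto\sum_{n\in\mathbb N^d}\prod_i\binom{\nabla_i}{n_i}v\otimes_\sigma(w-1)^n.\tag{2.1}$$
Here $\nabla_i=\nabla(T_i\partial_{T_i})$, and $w_i=\sigma'(T_i)/\sigma(T_i)\in1+\xi\mathbb B^\dagger(S)$ is formed in the log structure. Away from $D$, the same formulas define $\mathbb M(V)$ on the $v$-site. Its fibre at a $\overline{\mathbb Q}_p$-point $x$ is canonically $V_x\otimes B_{\rm dR}$.

**Lemma 2.3.** *Let ${\rm Fil}$ be a Griffiths transverse filtration by subbundles, with graded Higgs bundle $(H,\Theta)$. Then (2.1) preserves the finite projective $\mathbb B^\dagger(S)$-modules*
$$\mathbb M^\dagger(S)=\sum_i{\rm Fil}^i\overline V\otimes_\sigma\xi^{-i}\mathbb B^\dagger(S).$$
*Moreover $\mathbb M^\dagger(S)/\xi=H\otimes S$, with transition maps $\exp\langle\Theta,(\sigma'-\sigma)/\xi\rangle$.*

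*Proof.* On the intersection of the two opens, choose a finitely generated integral model of the coordinate ring that maps into some $\mathbb A_s(S)$, and a finitely generated lattice in $\overline V$. The $\nabla_i$ preserve the lattice up to a fixed power of $p$. So the $n$-th coefficient in (2.1) has denominator $p^{O(|n|)}$, and the series converges by Lemma 2.1(2). The rest follows from Griffiths transversality. ∎

### 2.3. Canonical extensions

A good pair is *adapted* to a regular connection $V$ on $X-D$ if the exponents of $V$ lie in $\mathbb Z+\ker\tau$. In that case $V$ has a unique locally free logarithmic extension $\overline V$ whose residues have eigenvalues in $\ker\tau$ [De, II.5]. Since $\ker\tau$ is a subgroup, $\overline V$ is functorial in $V$ and commutes with tensor operations and with pull-back along morphisms of good pairs.

**Lemma 2.4.** *The rational Chern classes of $\overline V$ vanish, and $\overline V$ is slope semistable as a logarithmic connection.*

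*Proof.* Identify $\overline{\mathbb Q}_p$ with $\mathbb C$ and put $N_k=k!\,{\rm ch}_k$. Let $G_{i,\lambda}\subset\overline V|_{D_i}$ be the generalized eigenbundles of the residues. Up to sign, the Atiyah class of $\overline V$ is the sum of the Gysin images of the residues [EV, App. B]. Multiply by its $(k-1)$-st power and take the trace. This gives
$$N_k(\overline V)=-\sum_{i,\lambda}\lambda\cdot(D_i\hookrightarrow X)_*N_{k-1}(G_{i,\lambda}).$$
The nilpotent parts of the residues do not contribute, because the trace is additive along their kernel filtrations. The left side is a rational class, and the right side lies in $\ker\tau\otimes_{\mathbb Q}H^{2k}(X,\mathbb Q)$. So both vanish.

The same argument applies to the determinant of a saturated $\nabla$-stable subsheaf, which therefore has degree zero. ∎

## 3. Crystals on a semistable pair

Let $K/\mathbb Q_p$ be finite, with residue field $\kappa$ and uniformizer $\varpi$. Put $\mathfrak S=W(\kappa)[[u]]$, $\varphi(u)=u^p$ and $\mathfrak m=(p,u)$. Let $E(u)$ be the Eisenstein polynomial of $\varpi$, of degree $e$. Map $\mathfrak S\to A_{\inf}$ by $u\mapsto[\varpi^\flat]$, and take $\xi$ to be the image of $E$. Put $q=[\epsilon]$, so that $\varphi(\xi)$ is a unit multiple of $[p]_q$.

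Let $(\mathcal X,\mathcal D)$ be a projective strictly semistable pair over $\mathcal O_K$, with ample bundle $\mathcal O(1)$ and special fibre $X_0$. We assume that its generic fibre $(X,D)$ is geometrically connected of dimension $d\ge1$.

### 3.1. The category of crystals

Cover $X_0$ by finitely many affine opens ${\rm Spec}\,R_\alpha\subset\mathcal X$, each étale over a ring
$$\mathcal O_K[T_0,\dots,T_b,T_{b+1}^{\pm1},\dots,T_d^{\pm1}]/(T_0\cdots T_a-\varpi).$$
We require $T_0,\dots,T_b$ to cut out the irreducible components of $X_0\cup\mathcal D$ that meet the chart.

Lift $\widehat R_\alpha$ to an $\mathfrak m$-completely étale algebra $A_\alpha$ over $W(\kappa)[T_0,\dots,T_b,T_{b+1}^{\pm1},\dots,T_d^{\pm1}]$, where $u=T_0\cdots T_a$. Then $A_\alpha$ is regular and $A_\alpha/E=\widehat R_\alpha$. The rule $\varphi(T_i)=T_i^p$ defines a finite flat Frobenius lift. For each component $j$ of $X_0\cup\mathcal D$, let $x_{\alpha,j}\in A_\alpha$ be the corresponding coordinate, or $1$ if $j$ misses the chart.

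Put
$$P_{\alpha\beta}=\Big((A_\alpha\otimes_{\mathfrak S}A_\beta)[v_j^{\pm1}]\Big/\Big(x_{\beta,j}-v_jx_{\alpha,j},\ \prod_{j\subset X_0}v_j-1\Big)\Big)^\wedge,\qquad\varphi(v_j)=v_j^p.$$
Eliminating the $x_{\beta,j}$ shows that $P_{\alpha\beta}$ is completely étale over a $d$-dimensional torus over $A_\alpha$, and similarly over $A_\beta$. It surjects onto the completed ring $\widehat R_{\alpha\beta}$ of the overlap. The kernel $J$ is locally generated by $E$ and $d$ relative coordinates. Define the prismatic envelope
$$\Delta_{\alpha\beta}=P_{\alpha\beta}\{\varphi(J)/\varphi(E)\}^\wedge,$$
and define $\Delta_{\alpha\beta\gamma}$ in the same way.

**Lemma 3.1.**

1. *The ring $\Delta_{\alpha\beta}$ is flat over $A_\alpha$ and $A_\beta$, and faithfully flat over the overlap. Its formation commutes with base change of the bounded prism $(A_\alpha,\varphi(E))$. For a finite $A_\alpha$-module $M$, the module $M\otimes\Delta_{\alpha\beta}$ is complete.*
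2. *The ring $\Delta_{\alpha\beta}/\mathfrak m$ is the logarithmic PD envelope of the overlap in the product of the two charts of $X_0$ over the log point.*

*The same holds for $\Delta_{\alpha\beta\gamma}$.*

*Proof.* For item (1): Prismatic envelopes of relatively regular sequences are completely flat and commute with base change [BS, Prop. 3.13]. Over a noetherian ring this gives flatness and the assertion about completeness [St, Tag 0912].

For item (2): Setting $u=0$ turns $\varphi(E)$ into a unit multiple of $p$, and the envelope into a PD envelope [BS, §2.5]. The ring $P_{\alpha\beta}/\mathfrak m$ is an exactification of the log diagonal. ∎

**Definition 3.2.** A *crystal* $M$ consists of finite $A_\alpha$-modules $M_\alpha$ and isomorphisms $M_\beta\otimes\Delta_{\alpha\beta}\cong M_\alpha\otimes\Delta_{\alpha\beta}$ satisfying the cocycle condition.

By Lemma 3.1, crystals form an abelian category with internal Homs, and compatible systems modulo the powers of $\mathfrak m$ have limits. Frobenius pull-back $\varphi^*$ is an exact functor. The torsion submodule $\ker(M\to M^{\vee\vee})$, with duals taken over a fixed quotient of $\mathfrak S$, is a subcrystal.

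By [Ka, Thm. 6.2], crystals killed by $\mathfrak m$ are the coherent sheaves on $X_0$ with a quasi-nilpotent logarithmic connection. Their subcrystals are the $\nabla$-stable subsheaves.

### 3.2. Realizations

**Construction 3.3.** Let $S$ be log affinoid perfectoid over the generic fibre of ${\rm Spf}\,\widehat R_\alpha$, framed by $T_1,\dots,T_d$. Put $T_0^\flat=\varpi^\flat/(T_1^\flat\cdots T_a^\flat)$. Then $T_i\mapsto[T_i^\flat]$ defines a $\delta$-map $A_\alpha\to\mathbb A_{\inf}(S)$.

For two such frames, the ratios of the chosen roots of $x_{\beta,j}$ and $x_{\alpha,j}$ are units, by normality. They define a unit $v_j^\flat$, and $v_j\mapsto[v_j^\flat]$ gives a $\delta$-map $P_{\alpha\beta}\to\mathbb A_{\inf}(S)$. It sends $J$ into $(\xi)$, so it extends to $\Delta_{\alpha\beta}$. Therefore
$$M(S)=M_\alpha\otimes_{A_\alpha}\mathbb A_{\inf}(S)$$
is independent of the frame, and $(\varphi^*M)(S)=\varphi^*(M(S))$.

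**Construction 3.4.** Put $\widetilde A_\alpha=A_\alpha\widehat\otimes_{\mathfrak S}A_{\inf}$. For $1\le i\le d$, let $\gamma_i$ be the $A_{\inf}$-linear $\delta$-automorphism that multiplies $T_i$ by $q$, multiplies $T_0$ by $q^{-1}$ if $i\le a$, and fixes the other coordinates. The pair $({\rm id},\gamma_i)$ induces a $\delta$-map $\Delta_{\alpha\alpha}\to\widetilde A_\alpha$. So $\gamma_i$ acts semilinearly on $M_\alpha\otimes\widetilde A_\alpha$, functorially in $M$ and compatibly with $\varphi^*$.

The $\delta$-ring $\widetilde A_\alpha/(q-1)$ is $\varphi(E)$-torsion-free. Hence the maps induced by $({\rm id},\gamma_i)$ and $({\rm id},{\rm id})$ agree modulo $q-1$ on the generators of the envelope. If $M$ is killed by $p$, it follows that
$$\gamma_i\equiv1\pmod{q-1}\quad\text{on }M_\alpha\otimes\widetilde A_\alpha.\tag{3.1}$$

**Lemma 3.5.** *The ring $\Delta'=(\Delta_{\alpha\beta}/p)[z]/(z^p-u)$ is reduced.*

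*Proof.* For a generic point $\eta$ of the overlap in $X_0$, let $\Lambda$ be the valuation ring of a completed algebraic closure of ${\rm Frac}(A_\alpha/p)_\eta$. Extend $\kappa[[u]]\to\Lambda$ to $\mathcal O_C^\flat$. The map
$$\Delta'\to\prod_\eta\Delta_{\alpha\beta}\widehat\otimes_{A_\alpha}\Lambda$$
is injective modulo $z$, because $\Delta_{\alpha\beta}/\mathfrak m$ is flat over the reduced scheme $X_0$. The source is $z$-adically separated and the target is $z$-torsion-free, so the map is injective. It suffices to show that each factor is reduced.

Base change along the $\delta$-map $A_\alpha\to W(\Lambda)$, and choose roots of the coordinates $T_i'$ of the chart $\beta$ in $W(\Lambda)/E$. The elements $w_i=T_i'/[T_i'^\flat]$ are étale coordinates on $P_{\alpha\beta}\widehat\otimes W(\Lambda)$, with $\varphi(w_i)=w_i^p$. Locally $J$ becomes $(E,w_i-1)$. So the envelope becomes a base change of the $d$-fold completed tensor power of
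$$Q=\mathbb Z_p[[q-1]][w]\{(w^p-1)/[p]_q\}^\wedge.$$

We use the $q$-divided powers of [Pr, ALB]:
$$e_n=\frac{(w-1)(w-q)\cdots(w-q^{n-1})}{[n]_q!}.$$
They lie in $Q$. Indeed, $[n]_q!$ is a unit times $\prod_{j\ge1}\Phi_{p^j}(q)^{\lfloor n/p^j\rfloor}$. Modulo $\Phi_{p^j}(q)$, a product of $p^j$ consecutive factors of the numerator equals $w^{p^j}-1=\varphi^{j-1}(w^p-1)$, which is zero. As $Q$ is flat over $\mathbb Z_p[[q-1]]$, the numerator is divisible by $[n]_q!$.

Modulo $q-1$ the $e_n$ are the usual divided powers, so they form a topological basis of $Q$. Under $w\mapsto q^m$, the element $e_n$ maps to $0$ if $m<n$, and to a unit times $(q-1)^n$ if $m=n$. By triangularity, these evaluations embed $\Delta_{\alpha\beta}\widehat\otimes\Lambda$ in a product of copies of $\Lambda$. ∎

### 3.3. Lattices and semistability

For $1\le n<\infty$ put $\mathfrak S_n=\mathfrak S/\varphi^n(E)$, and put $\mathfrak S_\infty=\kappa[[u]]$. These are complete discrete valuation rings with uniformizer $u$, and
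$$\mathfrak S_n/u^N=\kappa[u]/u^N\qquad(N\le ep^n).\tag{3.2}$$

A crystal has *level $n$* if it is a $u$-torsion-free $\mathfrak S_n$-module. Then $\varphi^*M$ has level $n+1$, with $\infty+1=\infty$. An *isogeny* is an injection whose cokernel is killed by a power of $u$. The Hilbert polynomial of $\overline M=M/u$ is additive in $M$ and invariant under isogeny.

The rings $A_\alpha\otimes\mathfrak S_n$ are regular, so $\overline M$ is a perfect complex on $X_0$. Also $\overline{\varphi^*M}=LF^*\overline M$, where $F$ is the absolute Frobenius of $X_0$. Define $\deg M=c_1(\overline M)\cdot\mathcal O(1)^{d-1}$. Since $F^*$ acts on $K$-theory as the Adams operation $\psi^p$,
$$\deg\varphi^*M=p\deg M.\tag{3.3}$$

Write Hilbert polynomials as $\sum a_im^i/i!$, and define the slope of a $d$-dimensional sheaf as $a_{d-1}/a_d$. By Riemann–Roch [Fu, §18.3],
$$a_d(\overline M)={\rm rk}M\cdot a_d(\mathcal O),\qquad a_{d-1}(\overline M)=\deg M+{\rm rk}M\cdot a_{d-1}(\mathcal O).$$
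In particular, saturating a subcrystal does not decrease its degree.

**Definition 3.6.** Let $M$ be a crystal of level $n$.

1. It is a *lattice* if $\overline M$ is pure of dimension $d$.
2. It is *numerically trivial* of rank $r$ if $\overline{\varphi^{j*}M}$ has the Hilbert polynomial of $\mathcal O_{X_0}^{\oplus r}$ for all $j\ge0$.
3. A lattice of degree zero is *generically semistable* if all its subcrystals have degree $\le0$. It is *semistable* if $\overline M$ is a slope semistable connection.

Lattices are torsion-free over $A_\alpha\otimes\mathfrak S_n$. The functor $\varphi^*$ preserves lattices, since $\overline{\varphi^*M}$ embeds in the flat pull-back $\varphi^*(M/u)$. Numerical triviality depends only on $\overline M$, and is preserved by $\varphi^*$ and by isogeny. A semistable lattice is generically semistable.

The next result is Langton's theorem, with the proof of [HL, Thm. 2.B.1].

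**Proposition 3.7.** *A generically semistable lattice contains an isogenous semistable lattice.*

*Proof.* Start with $M^0=M$. If $\overline{M^i}$ is not semistable, let $F^i$ be its maximal destabilizing subconnection and $G^i$ the quotient. Put $M^{i+1}=\ker(M^i\to G^i)$. There is an exact sequence
$$0\to G^i\to\overline{M^{i+1}}\to F^i\to0,$$
so $M^{i+1}$ is a lattice.

Suppose that the process does not stop. The slope of $F^{i+1}$ is at most that of $F^i$, and is smaller unless $F^{i+1}\cap G^i=0$. These slopes lie in a discrete set that is bounded below. So for large $i$ we have inclusions $F^{i+1}\subset F^i$ and $G^i\subset G^{i+1}$ that are isomorphisms outside codimension two. The pure sheaves $G^i$ then lie in a common coherent reflexive hull, so the inclusions are eventually equalities.

Renumber so that this holds from $i=0$. Then $M^0/M^j$ is flat over $\mathfrak S_n/u^j$ with reduction $G^0$. The kernel of $M^0\to\varprojlim M^0/M^j$ is a subcrystal with reduction $F^0$. It has positive degree, which is a contradiction. ∎

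Fix $r$. Let $\mathcal S_n$ be the class of semistable, numerically trivial lattices of rank $r$ and level $n$.

**Proposition 3.8.** *For each $N$, the crystals $M/u^N$ with $M\in\mathcal S_n$ and $ep^n\ge N$, including $n=\infty$, fall into finitely many isomorphism classes.*

*Proof.* First let $N=1$. Embed the bundle $\omega$ of logarithmic differentials of $X_0$ as a subbundle of a sum of copies of $\mathcal O(m)$. A proper non-zero step $G$ of the Harder–Narasimhan filtration of the sheaf $\overline M$ is not $\nabla$-stable. So the $\mathcal O$-linear map $G\to(\overline M/G)\otimes\omega$ is non-zero, and consecutive slopes differ by at most $m$. This bounds the maximal slope of $\overline M$.

Pure sheaves on a projective scheme with fixed Hilbert polynomial and bounded maximal slope form a bounded family [La04, Thm. 4.2]. As $\kappa$ is finite, only finitely many sheaves occur. Each of them carries finitely many connections.

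For crystals $G,G'$ killed by $\mathfrak m$, the group ${\rm Hom}(G,G')$ and the group of extensions as connections are both finite. An extension of $G$ by $G'$ that is killed by $p$ defines a morphism $G\to G'$, by multiplication by $u$. If this morphism vanishes, the extension is one of connections. So ${\rm Ext}^1(G,G')$ is finite in the category of crystals killed by $p$. The proposition follows from (3.2) by induction on $N$. ∎

## 4. The Frobenius flow

### 4.1. Frobenius preserves semistability in characteristic $p$

**Proposition 4.1.** *If $M$ is a generically semistable lattice of level $\infty$, then so is $\varphi^*M$.*

*Proof.* Let $N\subset\varphi^*M$ be a saturated subcrystal. We must show that $\deg N\le0$. We descend $N$ along the relative Frobenius.

*Local descent.* Work on one chart and put $A=A_\alpha/p$. Grade
$$\varphi^*M_\alpha=\bigoplus_{0\le j_0,\dots,j_d<p}T^j\otimes M_\alpha$$
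by $\mathbb F_p^d$, giving $T^j$ the degree $(\lambda_i)$ for which $\gamma_i(T^j)=q^{\lambda_i}T^j$.

Extend scalars to $\mathcal O_C^\flat$ and put $\partial_i=(\gamma_i-1)/(q-1)$. By (3.1), $\gamma_i\equiv1$ modulo $(q-1)^p$ on the closed span of $1\otimes M_\alpha$. So $\partial_i$ preserves the part of degree $\lambda$, and is congruent to $\lambda_i$ modulo $q-1$ there. Hence $\lim_k\partial_i^{p^k}$ acts on this part as $\lambda_i$. The scalar extension of $N_\alpha$ is closed, and is $\partial_i$-stable by (3.1). Therefore $N_\alpha$ is a graded submodule.

Put $A'=A[z]/(z^p-u)$ and $M'=M[z]/(z^p-u)$. Let $F':A'\to A$ send $a\in A$ to $a^p$ and $z$ to $u$. It identifies $M'_\alpha$ with the part of degree zero. Put $N'_\alpha=N_\alpha\cap M'_\alpha$. It is saturated in $M'_\alpha$, and it generates $N_\alpha$ once the $T_i$ are inverted. Since $F'$ is finite flat after inverting $u$, we get
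$$F'^*N'_\alpha[1/u]=N_\alpha[1/u].\tag{4.1}$$

*Gluing.* Embed the torsion-free module $M'_\beta/N'_\beta$ in a free module. The gluing of $M'$ gives a map
$$N'_\alpha\to(M'_\beta/N'_\beta)\otimes\Delta'\subset\Delta'^{\oplus k}.$$
By (4.1), and because $N$ is a subcrystal, its entries are killed by $F':\Delta'\to\Delta_{\alpha\beta}/p$. This map is injective by Lemma 3.5. So $N'$ is a subcrystal of $M'\cong M^{\oplus p}$. It has rank $p\cdot{\rm rk}N$, and $\deg N'\le0$.

*Degrees.* We have $\varphi^*N'\subset(\varphi^*M)[z]/(z-u)^p$. The filtration by powers of $z-u$ induces a filtration on $\varphi^*N'$, whose graded pieces are subcrystals
$$N_0\subset N_1\subset\dots\subset N_{p-1}\subset\varphi^*M.$$
By (4.1), $N_0[1/u]=N[1/u]$. The ranks of the $N_i$ add up to $p\cdot{\rm rk}N$, and $N$ is saturated. So each $N_i$ is isogenous to $N$. By (3.3),
$$p\deg N=\deg\varphi^*N'=p\deg N'\le0.\qquad∎$$

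### 4.2. The crystal of a graded Higgs sheaf

Let $H=\bigoplus H^i$ be a torsion-free sheaf of rank $r$ on $X$, with a Higgs field $\Theta:H^i\to H^{i-1}\otimes\Omega^1(\log D)$.

**Construction 4.2.** Extend $H^i$ to a torsion-free coherent sheaf $\mathcal G^i$ on $\mathcal X$, and put $\mathcal H^i=(\mathcal G^i)^{\vee\vee}\cap\mathcal G^i[1/p]$. Then $\mathcal H^i/\varpi$ is pure, since it embeds in the reduction of a reflexive sheaf. Put $\mathcal H=\bigoplus\mathcal H^i$.

The ring $(\mathfrak S/E^2)[1/p]$ is canonically a $K$-algebra. Let
$$\sigma_\alpha:R_\alpha[1/p]\to(A_\alpha/E^2)[1/p]$$
be the $K$-algebra lift that fixes $T_1,\dots,T_d$. The difference $\sigma_\beta-\sigma_\alpha$ is a logarithmic derivation with values in $(J/J^2)[1/p]$. So
$$h_{\alpha\beta}=\varphi(\sigma_\beta-\sigma_\alpha)/\varphi(E)$$
is a cocycle of logarithmic derivations with values in $(\Delta_{\alpha\beta}/\varphi(E))[1/p]$. Define
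$$M(H)_\alpha=\mathcal H\otimes_{\widehat R_\alpha,\varphi}A_\alpha/\varphi(E),$$
glued by the finite sums $\exp\langle\Theta,h_{\alpha\beta}\rangle$. After rescaling the $\mathcal H^i$ by powers of $p$, the field $\Theta$ is so divisible that these maps and their inverses are integral. Then $M(H)$ is a lattice of level $1$.

Suppose that $H$ is the graded Higgs bundle in Lemma 2.3. Identify $\mathbb A_{\inf}(S)/\varphi^n(\xi)$ with $S^+$ through $\theta\circ\varphi^{-n}$. Comparing transition maps gives
$$(\varphi^{(n-1)*}M(H))(S)[1/p]=\mathbb M^\dagger(S)/\xi.\tag{4.2}$$

**Proposition 4.3.** *Suppose that $(H,\Theta)$ is geometrically slope semistable, with vanishing rational Chern classes. Then $M(H)$ is numerically trivial, and $\varphi^{(n-1)*}M(H)$ is generically semistable for every $n\ge1$.*

*Proof.* The grading gives a filtration of $M(H)$ whose graded pieces are glued by the identity. So the reduction of $\varphi^{(n-1)*}M(H)$ has class $\psi^{p^n}[\mathcal H/\varpi]$. As $\mathcal X$ is regular, its Hilbert polynomial is that of $\psi^{p^n}[H]$ on $X$. This proves numerical triviality.

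Let $N\subset\varphi^{(n-1)*}M(H)$ be a saturated subcrystal. View $\mathfrak S_n$ as an $\mathcal O_K$-algebra through $\varphi^n$. Put $\mathcal X_n=\mathcal X\otimes\mathfrak S_n$, with generic fibre $X_n$.

After extending scalars to $C$, the operator $\gamma_i$ equals $g_i\exp(c\Theta_i)$. Here $c=\theta((q-1)/\xi)\ne0$, and $g_i$ rescales the coordinates by a primitive $p^n$-th root of unity. Taking the logarithm of $\gamma_i^{p^n}$ shows that $N_\alpha\widehat\otimes C$ is stable under $\Theta_i$, and hence under $g_i$. So $N_\alpha$ is graded by $(\mathbb Z/p^n)^d$.

As in (4.1), $N_\alpha[1/p]$ is the pull-back of its part of degree zero. This part is a $\Theta$-stable submodule of $H\otimes\widehat R_\alpha\otimes\mathfrak S_n$. The gluing maps preserve pull-backs of $\Theta$-stable submodules. By faithful flatness, the submodules therefore agree on overlaps. By GAGA they define a Higgs subsheaf $H'$ on $X_n$, and $\deg H'\le0$.

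It remains to show that $\deg N=p^n\deg H'$. Let $G$ be a coherent sheaf on $X_n$. Pull a model of $G$ back to the rings $A_\alpha\otimes\mathfrak S_n$, divide by the $u$-torsion, and glue by the identity. This gives a crystal $\Psi(G)$, which is well defined and exact in $G$ up to isogeny. Filtering $H'$ by the grading of $H$, we are reduced to showing that
$$\deg\Psi(G)=p^n\deg G.$$
Both sides are additive, and vanish on $\mathcal O$ and on sheaves supported in codimension two. So both are homomorphisms in $\det G\in{\rm Pic}(X_n)$. The scheme $\mathcal X_n$ is normal and locally has finite regular covers, so every line bundle on $X_n$ has a power that extends to $\mathcal X_n$. For such a bundle, $\overline{\Psi(G)}$ is the $n$-th relative Frobenius pull-back of its reduction, and the formula holds. ∎

### 4.3. Recurrence

**Proposition 4.4.** *Let $H$ be as in Proposition 4.3. There are $\mathfrak M\in\mathcal S_\infty$, an integer $f\ge1$ and an isogeny $\mathfrak M\to\varphi^{f*}\mathfrak M$ with the following property. For every $N$, there are $n$ and a lattice $M_n$ isogenous to $\varphi^{(n-1)*}M(H)$ such that*
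$$M_n/u^N\cong\mathfrak M/u^N.$$

*Proof.* Call $M'\in\mathcal S_{n+1}$ a *$c$-successor* of $M\in\mathcal S_n$ if $u^c\varphi^*M\subset M'\subset\varphi^*M$.

Successors can be transported. Suppose that $M/u^N\cong L/u^N$ with $N>c$. Then $\varphi^*M\cong\varphi^*L$ modulo $u^{pN}$. So a $c$-successor $M'$ of $M$ determines a subcrystal $L'\subset\varphi^*L$, with $M'\cong L'$ modulo $u^{pN-c}$. In particular $L'$ is a $c$-successor of $L$, and
$$M'/u^{N+1}\cong L'/u^{N+1}.\tag{4.3}$$

*A uniform bound.* We claim that there are $c$ and $n_0$ such that every $M\in\mathcal S_n$ with $n_0\le n<\infty$ has a $c$-successor. If not, choose lattices $M^{(i)}$, of levels tending to infinity, such that $M^{(i)}$ has no $i$-successor. By Proposition 3.8, we may pass to a subsequence along which $M^{(i)}/u^N$ is eventually constant for each $N$. These reductions have a limit in $\mathcal S_\infty$. By Propositions 4.1 and 3.7, the limit has a $c$-successor for some $c$. Transporting it to $M^{(i)}$ for large $i$ gives a contradiction.

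*A periodic sequence.* Increase $n_0$ so that $ep^{n_0}>c$. By Propositions 4.3 and 3.7, some $M_{n_0}\in\mathcal S_{n_0}$ is isogenous to $\varphi^{(n_0-1)*}M(H)$. Choose successive $c$-successors $M_n$. By Proposition 3.8, there are $a\ge n_0$ and $f\ge1$ with
$$M_a/u^{c+1}\cong M_{a+f}/u^{c+1}.$$

We now choose the $M_n$ with $n>a+f$ again. For $n\ge a$, let $M_{n+f+1}$ be the successor of $M_{n+f}$ transported from the successor $M_{n+1}$ of $M_n$. By (4.3), we obtain isomorphisms
$$M_n\cong M_{n+f}\pmod{u^{c+1+n-a}}.$$
They are compatible with the inclusions $M_{n+1}\to\varphi^*M_n$ and with the maps $u^c:\varphi^*M_n\to M_{n+1}$.

For $j\ge a$, let $\mathfrak M_j\in\mathcal S_\infty$ be the limit of the truncations of $M_{j+kf}$ as $k\to\infty$. Then $\mathfrak M_{j+f}=\mathfrak M_j$, and $\mathfrak M_{j+1}$ is a $c$-successor of $\mathfrak M_j$. Take $\mathfrak M=\mathfrak M_a$. ∎

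### 4.4. Proof of Theorem 1.2

Let $H={\rm gr}\,\overline V$, and take $\mathfrak M$ as in Proposition 4.4.

*Local freeness.* We have $\mathfrak M_\alpha[1/u]\cong\varphi^{f*}\mathfrak M_\alpha[1/u]$. So the Fitting ideals of $\mathfrak M_\alpha[1/u]$ equal their $p^f$-th Frobenius powers, and are idempotent. Thus $\mathfrak M_\alpha[1/u]$ is projective of rank $r$, and $u^m\in{\rm Fitt}_r(\mathfrak M_\alpha)$ for some $m$.

Take $M_n\cong\mathfrak M$ modulo $u^{m+1}$. Then $u^m\in{\rm Fitt}_r(M_{n,\alpha})$, so $M_{n,\alpha}[1/p]$ is projective of rank $r$. By faithful flatness, $H$ is locally free. Hence ${\rm Fil}$ is a filtration by subbundles, and Lemma 2.3 and (4.2) apply.

*A finite local system.* For framed $S$, the module $\mathfrak M(S)[1/u]$ is finite projective over $S^\flat$ and carries a bijective $\varphi^f$-linear map. By [Kz, Prop. 4.1.1] and tilting, it is generated by fixed vectors on a finite étale cover of $S$. So the fixed vectors form an $\mathbb F_{p^f}$-local system of rank $r$ on the Kummer étale site of $X_C$. This local system is constant on $\widetilde X$. Choose a basis $b$ of it there.

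Let $X_{\alpha,\infty}$ be obtained from the generic fibre of ${\rm Spf}\,\widehat R_\alpha$ over $C$ by adjoining all roots of the coordinates. Put
$$S_\alpha=\widetilde X\times_XX_{\alpha,\infty},\qquad S_{\alpha\beta}=S_\alpha\times_{\widetilde X}S_\beta.$$
The $S_\alpha$ form a finite cover of $\widetilde X$. They and their fibre products are log affinoid perfectoid.

After multiplying $b$ by a power of $u$, we can lift it to tuples $b_\alpha\in\mathfrak M(S_\alpha)^r$ that agree on the $S_{\alpha\beta}$. Choose $h$ such that the span of each $b_\alpha$ contains $u^h\mathfrak M(S_\alpha)$.

*Approximate bases.* Take $M_n\cong\mathfrak M$ modulo $u^{h+1}$, and lift the reduction of $b_\alpha$ to $b'_\alpha\in M_n(S_\alpha)^r$. By Nakayama's lemma, the span of $b'_\alpha$ contains $u^hM_n(S_\alpha)$. By (4.2), $b'_\alpha$ is a basis of $\mathbb M^\dagger(S_\alpha)/\xi$. Since $b'_\alpha-b'_\beta$ is divisible by $u^{h+1}$, the transition matrices lie in
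$$1+\varpi^{1/p^n}{\rm Mat}_r(S_{\alpha\beta}^+).$$

Lift $b'_\alpha$ to a basis of $\mathbb M^\dagger(S_\alpha)$, and put $\lambda=[\varpi^\flat]^{1/p^{n+2}}$. By Lemma 2.1, for large $s$ the transition matrices satisfy
$$g_{\alpha\beta}\in1+\lambda^4{\rm Mat}_r(\mathbb A_s(S_{\alpha\beta})).$$

*Exact bases.* The presheaf $\mathbb A_s/\lambda$ is a direct sum of copies of $S\mapsto S^+/\theta(\lambda)$. By Lemma 2.2 and [DLLZa, Thm. 5.4.3], its first Čech cohomology for the cover $\{S_\alpha\}$ is almost zero. By dévissage, the same holds for $\mathbb A_s/\lambda^k$.

Suppose that $g_{\alpha\beta}=1+\lambda^kk_{\alpha\beta}$ with $k\ge3$. Then $(k_{\alpha\beta})$ is an additive cocycle modulo $\lambda^k$. So there are matrices $y_\alpha$ with $\lambda k_{\alpha\beta}\equiv y_\beta-y_\alpha$ modulo $\lambda^k$. It follows that
$$(1+\lambda^{k-1}y_\alpha)\,g_{\alpha\beta}\,(1+\lambda^{k-1}y_\beta)^{-1}\equiv1\pmod{\lambda^{2k-2}}.$$
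Since $\mathbb A_s$ is $\lambda$-adically complete, iteration gives bases of the $\mathbb M^\dagger(S_\alpha)$ that agree on overlaps. They form a basis $\mathbf b$ of $\mathbb M^+$ on $\widetilde X$.

By Lemma 2.2, $\gamma(\mathbf b)=\mathbf b\rho(\gamma)$ with $\rho(\gamma)\in{\rm GL}_r(B_{\rm dR}^+)$. Choose a $C$-point of $X_{\alpha,\infty}$ away from $D$. Its fibre in $S_\alpha$ is the profinite set $\pi_1$. On this fibre, $\mathbf b$ is a continuous function $\pi_1\to{\rm GL}_r(B_s)$, after increasing $s$. So $\rho(\gamma)=\mathbf b(1)^{-1}\mathbf b(\gamma)$ is continuous with values in ${\rm GL}_r(B_s)$. ∎

## 5. The Riemann–Hilbert functor

### 5.1. Betti structures

Let $V$ be a regular connection on $U$. An *adapted alteration* is a proper, surjective, generically finite map $U'=X'-D'\to U$, where $(X',D')$ is a good pair adapted to $V|_{U'}$.

Adapted alterations exist. Compactify $U$ to a good pair, and let $m$ be a common denominator of the numbers $\tau(\lambda)$, for $\lambda$ an exponent of $V$. Adjoin $m$-th roots of finitely many local equations of the boundary components, and resolve singularities.

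**Definition 5.1.** A *Betti structure* on $V$ is a continuous $B_{\rm dR}$-representation $\mathbb L$ of $\pi_1(U)$, together with an isomorphism $\beta:\mathbb L\otimes\mathbb B_{\rm dR}\cong\mathbb M(V)$ on the $v$-site of $U_C$. We require that, on some adapted alteration, $\beta$ extend to an isomorphism $\mathbb L\otimes\mathbb B_{\rm dR}\cong\mathbb M(\overline V)$ on the pro-Kummer étale site of $X'_C$.

**Lemma 5.2.** *Betti structures are stable under pull-back, tensor products and duals. A morphism of connections induces a unique morphism between given Betti structures on them. In particular, a Betti structure is unique up to unique isomorphism.*

*Proof.* The extension property persists on every good pair mapping to $(X',D')$. For $Y\to U$, choose a subvariety of $Y\times_UU'$ that is an alteration of $Y$, then compactify and resolve it. This proves stability under pull-back. It also shows that two Betti structures have a common adapted alteration, which gives tensor products and duals.

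A morphism $V_1\to V_2$ extends to $\overline V_1\to\overline V_2$. By Lemma 2.2, the induced map $\mathbb L_1\otimes\mathbb B_{\rm dR}\to\mathbb L_2\otimes\mathbb B_{\rm dR}$ is a constant matrix on $\widetilde X'$. It is then constant on the universal cover of $U$, so it comes from a morphism $\mathbb L_1\to\mathbb L_2$. ∎

**Theorem 5.3.** *Every regular connection on $U$ has a Betti structure.*

*Proof.* By [dJ, Thm. 6.5], there is an adapted alteration such that $(X',D')$ is the generic fibre of a projective strictly semistable pair over some $\mathcal O_K$, with $\overline V$ defined over $K$. By Lemma 2.4, $\overline V$ is semistable with vanishing rational Chern classes.

A semistable logarithmic connection has a canonical Griffiths transverse filtration whose graded Higgs sheaf is torsion-free and semistable ([Si10] for curves, [La14, Thm. 5.5] in general). This filtration is obtained from the trivial one by successive Harder–Narasimhan modifications, so it is defined over $K$. Theorem 1.2 now gives a Betti structure $(\mathbb L',\beta')$ on $V|_{U'}$.

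*Descent of $\mathbb L'$.* After a further alteration, we may assume that $U'\to U$ is generically Galois, with group $G$ acting on $(X',D')$. By uniqueness, $\mathbb L'$ is $G$-equivariant. So it defines a representation of $\pi_1(U^\circ)$, where $U^\circ\subset U$ is the open set over which $U'$ is finite étale.

The map $U'\to U$ is finite over the generic point of each divisor in $U-U^\circ$. Let $x'$ be a general point of a divisor above it, with image $x$. Inertia acts through the stabilizer of $x'$ in $G$ on $\mathbb L'_{x'}=V_x\otimes B_{\rm dR}$, and this action is trivial. By purity of the branch locus, $\mathbb L'$ comes from a representation $\mathbb L$ of $\pi_1(U)$.

*Descent of $\beta'$.* For $x\in U(\overline{\mathbb Q}_p)$, the map $\beta'_{x'}:\mathbb L_x\to V_x\otimes B_{\rm dR}$ is independent of the point $x'$ above $x$. Indeed, it is $G$-equivariant, and $G$ permutes the connected components of the fibre transitively. By Lemma 5.2, it is also constant along every smooth connected curve mapping to the fibre.

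Let $U''$ be a resolution of $(U'\times_UU')_{\rm red}$. By Lemma 5.2, the two pull-backs of $\beta'$ to $U''$ differ by an automorphism of $\mathbb L|_{U''}$. This automorphism is the identity at every point, hence is the identity. Proper surjections are $v$-covers, so $\beta'$ descends to $U$. ∎

### 5.2. Proof of Theorem 1.1

Let $\mathbb L(V)$ be the Betti structure of $V$. By Lemma 5.2 this is a tensor functor. It is exact because $\mathbb L(V)_x=V_x\otimes B_{\rm dR}$.

For item (1): This follows from uniqueness, since $\tau$ is Galois-invariant.

For item (2): Theorem 1.2 gives the assertion for the open image of $\pi_1(U')$ in $\pi_1(U)$. The basis constructed there has coordinates in $\mathbb B^\dagger(C)[1/\xi]$ at every point over $U'(\overline{\mathbb Q}_p)$. So $\pi_1(U)$ preserves $V_x\otimes\mathbb B^\dagger(C)[1/\xi]$. The finitely many translates of the given lattice span a stable lattice over the discrete valuation ring $\mathbb B^\dagger(C)$. In a basis of this lattice, the representation is continuous over some $B_s$, because multiplication by $\xi$ is a closed embedding of $B_s$ into itself.

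For item (3): Let $\mathcal G$ be the Tannakian group of regular connections, based at $x$. Then $\mathbb L$ is a homomorphism $\pi_1(U)\to\mathcal G(B_{\rm dR})$. Take a Galois adapted alteration on which $\beta$ extends. The logarithmic Poincaré lemma, and the computation of the direct image of $\mathcal O\mathbb B_{\rm dR,log}$ [DLLZb, §§2.4, 3.6], identify the cohomology of $\mathbb M(\overline V)$ with the logarithmic de Rham cohomology of $\overline V$ tensored with $B_{\rm dR}$. No residue has a positive integer eigenvalue, so by [De, II.6],
$$\dim H^i(X'_{C,\text{prokét}},\mathbb M(\overline V))=\dim H^i_{\rm dR}(U',V).\tag{5.1}$$

For $i=0$, this and Lemma 2.2 prove the assertion on $U'$. Taking $G$-invariants proves it on $U$. Every $B_{\rm dR}$-representation of $\mathcal G$ is the kernel of a map $V_1\otimes B_{\rm dR}\to V_2\otimes B_{\rm dR}$. So restriction to $\pi_1(U)$ is fully faithful on all such representations. In particular, the map on $H^1$ is injective, both on $U$ and on $U'$.

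By Lemma 2.2, $H^1(\pi_1(U'),\mathbb L)$ injects into $H^1(X'_{C,\text{prokét}},\mathbb M(\overline V))$. So (5.1) proves the assertion for $i=1$ on $U'$.

Finally, $H^1(\pi_1(U),\mathbb L)$ injects into $H^1(\pi_1(U'),\mathbb L)^G$. We also have $H^1_{\rm dR}(U,V)=H^1_{\rm dR}(U',V)^G$. Indeed, over $\mathbb C$, the orbifold fundamental group of $[U'/G]$ maps onto that of $U$, with kernel normally generated by elements of finite order. Counting dimensions proves the assertion on $U$.

For item (4): Choose an alteration on which $L$ has unipotent monodromy at infinity. There $D_{\rm dR,log}(L)$ has nilpotent residues, so it is the extension $\overline V$ of $V=D_{\rm dR}(L)$. It is associated with $L$ on the whole pro-Kummer étale site [DLLZb, Thm. 3.2.12 and §3.4]. So $L\otimes B_{\rm dR}$ is a Betti structure on $V$. ∎

## 6. Application: rigid connections

Fix an isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$ and write $B=B_{\rm dR}$. Let $\Gamma$ be the topological fundamental group of $U$. It is finitely generated, with profinite completion $\pi_1(U)$. Let $\delta_i\in\Gamma$ be loops around the boundary components of a good compactification.

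In this section, $\mathcal G$ is the Tannakian group of regular connections with quasi-unipotent monodromy at infinity. A $B$-representation $W$ of $\mathcal G$ gives two representations of $\Gamma$: the complex monodromy $W^{\rm top}$ and the $p$-adic monodromy $\mathbb L(W)$.

**Lemma 6.1.** *The functor $\mathbb L:{\rm Rep}_B(\mathcal G)\to{\rm Rep}_B(\Gamma)$ is fully faithful, and its essential image is closed under extensions.*

*Proof.* Full faithfulness was shown in §5.2.

We claim that a $\Gamma$-extension of continuous representations is continuous. Rescale the lattice in the subrepresentation so that the extension splits modulo $\xi$; this is possible because $\Gamma$ is finitely generated. A subgroup of finite index then acts through $1+p^2{\rm Mat}(\mathcal O_C)$ modulo $\xi$. Fix $k$. For large $s$, its generators act modulo $\xi^k$ through $1+p^2{\rm Mat}(\Lambda)$, where $\Lambda=\mathbb A_s(C)/(\xi/p^s)^k$. Each ring $\Lambda/p^j$ is a union of finite rings, because $C=\mathbb C_p$. So the action modulo $p^j$ has finite image, which proves the claim.

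Now take a class in $H^1(\Gamma,\mathbb L(W))$, and embed $W$ in some $V\otimes B$. By Theorem 1.1(3), the class dies after we enlarge $V$. It therefore comes from a $\Gamma$-invariant vector of $(V\otimes B)/W$. This vector is $\mathcal G$-invariant, so the class comes from an extension of representations of $\mathcal G$. ∎

**Lemma 6.2.** *Let $W$ carry an action of a finite commutative $B$-algebra $\Lambda$. For each $i$, there is a $\Lambda$-module with commuting operators $g$ of finite order and $N$ nilpotent, such that $(W^{\rm top},\delta_i)$ and $(\mathbb L(W),\delta_i)$ are isomorphic to it with the operators $g\exp(cN)$ and $g\exp(c'N)$, for some $c,c'\in B^\times$.*

*Proof.* It suffices to construct these isomorphisms naturally for finitely many connections $V$ at a time. Take a common Galois adapted alteration, and a general point $x'$ of a divisor above the $i$-th boundary component. The image $g$ of $\delta_i$ in $G$ fixes $x'$. Choose coordinates at $x'$ such that $g$ multiplies the equation $T$ of the divisor by a primitive $m$-th root of unity $\zeta$, and fixes the other coordinates. Let $N$ be the residue on $\overline V_{x'}$.

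Up to the sign convention for $N$, the complex monodromy is $g\exp(2\pi\sqrt{-1}\,N/m)$. The isomorphism $\beta$ identifies $\mathbb L(V)$ with $\overline V_{x'}\otimes B$. The element $\delta_i$ multiplies $[T^\flat]$ by $\zeta\exp(t/m)$, for a suitable $t=\log[\epsilon]$. By (2.1), it acts as $g\exp(tN/m)$. ∎

*Proof of Theorem 1.3.* Let $\mathcal R$ be the variety of homomorphisms $\Gamma\to{\rm GL}_r$ with the same determinant as $V^{\rm top}$ and the same conjugacy classes at the $\delta_i$. Let $\Sigma$ be the finite set of open ${\rm GL}_r$-orbits in $\mathcal R$. Rigidity means that the orbit of $V^{\rm top}$ belongs to $\Sigma$.

Let $W$ be any connection whose orbit lies in $\Sigma$. For a connection with finite monodromy, uniqueness shows that the two monodromies agree. By this and Lemma 6.2, $\mathbb L(W)$ is a $B$-point of $\mathcal R$. We claim that its orbit is open.

Consider a formal arc through this point, given by a $B'[[y]]$-point of $\mathcal R$ with $B'/B$ finite. By Lemma 6.1, its truncations are of the form $\mathbb L(W_k)$, for a compatible system of representations $W_k$ of $\mathcal G$ that are free over $B'[y]/y^k$. Their determinants are constant, by full faithfulness. The local monodromies of $W_k^{\rm top}$ are conjugate to constant ones, by Lemma 6.2. So the $W_k^{\rm top}$ form an arc in $\mathcal R$ through $W^{\rm top}$. This arc lies in the open orbit, so each $W_k$ is a constant deformation. Hence the given arc lies in the orbit of $\mathbb L(W)$. This proves the claim.

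Every open orbit contains a $\overline{\mathbb Q}_p$-point. So $\mathbb L(W)\cong L_W\otimes B$ for a $\overline{\mathbb Q}_p$-representation $L_W$, and $W\mapsto L_W$ is a map $\Sigma\to\Sigma$. It is injective by Theorem 1.1(3), and it sends reducible objects to reducible objects. As $\Sigma$ is finite, it also sends irreducible objects to irreducible objects. Thus $L=L_V$ is irreducible.

The representation $L$ is defined over a finite extension $F/\mathbb Q_p$. Its traces equal those of the reduction modulo $\xi$ of a stable lattice in $\mathbb L(V)$, so they are integral. As $L$ is absolutely irreducible, it preserves an $\mathcal O_F$-lattice. It therefore extends continuously to $\pi_1(U)$.

By Theorem 1.1(1), the class of $L$ is fixed by an open subgroup of the Galois group. So $L$ extends to $\pi_1(U_K)$ for a suitable finite $K$, by Schur's lemma as in [Si92, Thm. 4]. By Petrov's theorem [Pe], a geometrically irreducible $\overline{\mathbb Q}_p$-local system on $U_K$ is de Rham after twisting by a character of ${\rm Gal}(\overline K/K)$. We may therefore assume, after enlarging $F$, that $L$ is de Rham.

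Let $V'$ be the summand of $D_{\rm dR}(L)\otimes_K\overline{\mathbb Q}_p$ on which $F$ acts through its given embedding. By Theorem 1.1(4),
$$\mathbb L(V')=L\otimes_FB\cong\mathbb L(V).$$
By Theorem 1.1(3), $V'\cong V$. ∎
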